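\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\BC}{\mathbb C}
\newcommand{\BA}{\mathbb A}
\newcommand{\BP}{\mathbb P}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CE}{\mathcal E}
\newcommand{\CL}{\mathcal L}
\newcommand{\CK}{\mathcal K}
\newcommand{\CO}{\mathcal O}
\newcommand{\fB}{\mathfrak B}
\newcommand{\IC}{\operatorname{IC}}
\newcommand{\IH}{\operatorname{IH}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title[]{Fomin--Kirillov algebras and factorizable sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{}
For the purposes of Schubert calculus, Fomin and Kirillov \cite{fk} defined a quadratic algebra $\CE_n$. It has generators $x_{ab}=-x_{ba}$ ($a\neq b$ in $\{1,\ldots,n\}$) and relations
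$$
x_{ab}^2=0,\qquad x_{ab}x_{cd}=x_{cd}x_{ab},\qquad
x_{ab}x_{bc}+x_{bc}x_{ca}+x_{ca}x_{ab}=0,
$$
where $a,b,c,d$ are pairwise distinct. The generators span a braided vector space, whose Nichols algebra $\fB_n$ is a quotient of $\CE_n$, cf.\ \cite{ms}. For $n=3,4,5$ the two algebras coincide and have dimensions $12$, $576$ and $8294400$. The case $n=5$ rests on computations of Roos and Gra\~na.

Two problems go back to these papers. The first is to decide whether $\CE_n$ is finite dimensional for $n\geq6$, cf.\ \cite{fk}. The second is to decide whether $\CE_n=\fB_n$ for all $n$, as was expected, cf.\ \cite{ms}, \cite{ma}, \cite{baz}. To our knowledge, neither algebra has been shown to be infinite dimensional for any $n$. The methods of \cite{afgv} dispose of all other conjugacy classes of $S_n$ ($n\geq7$) but leave the transpositions open, and \cite{ba} studies consequences of the hypothesis $\dim\fB_n<\infty$.

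We solve both problems. Our results (Theorems \ref{rel thm}, \ref{fk thm} and \ref{nich thm}) are the following.

(a) {\em The algebra $\CE_n$ is infinite dimensional for all $n\geq6$.}

(b) {\em For all $n\geq6$ the algebra $\fB_n$ has a defining relation of degree $14$. In particular it is not quadratic, and $\CE_n\neq\fB_n$.}

(c) {\em The algebra $\fB_n$ is infinite dimensional for all $n\geq8$.}

Together with \cite{afgv}, the proof of (c) completes the classification of finite dimensional pointed Hopf algebras over $S_n$ for $n\geq8$: there is only the group algebra (Corollary \ref{pointed}).

The method comes from the papers of Khoroshkin--Schechtman \cite{khs} and Bezrukavnikov--Finkelberg--Schechtman \cite{bfs}. There an algebraic object is encoded by a factorizable system of $\mathcal D$-modules, or perverse sheaves, on all symmetric powers of the line. Irreducible objects correspond to minimal extensions, and the cohomology of these extensions is the homology of the algebra, cf.\ \cite{khs}, Corollary 5.4. Kapranov and Schechtman \cite{kas} extended this dictionary to arbitrary Nichols algebras.

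We read the dictionary from geometry to algebra. For $\fB_n$ the sheaves come from Hurwitz spaces of coverings of degree $n$, as in Ellenberg--Tran--Westerland \cite{etw}. Chang \cite{c} computed their cohomology for $n\leq5$ by means of Bhargava's parametrizations of rings of small rank. No such parametrization is available for $n\geq6$, and instead of computing the cohomology we construct two classes in it.

The first class is algebraic and comes from coverings of degree $6$ and genus $2$. It gives the relation (b), which in turn produces a polynomial subalgebra of $\CE_n$. The second class is a holomorphic form and comes from coverings of degree $8$ and genus $0$. It contradicts a vanishing theorem that would hold if $\fB_8$ were finite dimensional.

\subsection{Open questions}
We do not decide whether $\fB_6$ and $\fB_7$ are finite dimensional. Statement (a) says nothing about this, since the polynomial generator that we construct maps to zero in $\fB_n$. Nor do we prove that $14$ is the first degree in which $\CE_n$ and $\fB_n$ differ.

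\subsection{}
All varieties, algebras and cohomology groups are over $\BC$. We write $Y_j$ for the $j$-th symmetric power of $\BA^1$, identified with the space of monic polynomials of degree $j$ in $t$. The open subset of squarefree polynomials is $Y_j^o$.

If $L$ is a local system on a smooth dense open subset of an irreducible variety $Y$, then $\IC(L)$ is the minimal extension of $L[\dim Y]$, and
$$\IH^k(Y;L):=H^{k-\dim Y}(Y;\IC(L)).$$
If $\rho:U\lra Y$ is dominant and generically finite, then $L_\rho$ is the local system $\rho_*\BC$ on a small dense open subset of $Y$.

\section{Nichols algebras and Hurwitz coverings}

Here we recall the dictionary and write it out for transpositions.

\subsection{}\label{nichols}
Let $V$ be a finite dimensional Yetter--Drinfeld module over a group $G$. Thus $V=\oplus_gV_g$ is a $G$-graded $G$-module with $hV_g=V_{hgh^{-1}}$. Its braiding is $c(x\otimes y)=gy\otimes x$ for $x\in V_g$.

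The tensor algebra $T(V)$ is a braided Hopf algebra in which $V$ is primitive. The Nichols algebra is $\fB(V)=T(V)/I$, where $I$ is the largest graded Hopf ideal lying in degrees $\geq2$. One has $I_2=\operatorname{Ker}(1+c)$.

Let $\Tor_{i,j}^{\fB(V)}$ be the part of degree $j$ in $\Tor_i^{\fB(V)}(\BC,\BC)$. In particular
$$\Tor^{\fB(V)}_{2,j}=I_j/(VI_{j-1}+I_{j-1}V)$$
is the space of defining relations of degree $j$. All these spaces are graded by $G$.

Let $\CL_j(V)$ be the local system on $Y_j^o$ with fibre $V^{\otimes j}$, on which the $i$-th generator of the braid group acts by $-c$ in the places $i,i+1$. It is also graded by $G$.

\subsection{Theorem}\label{dict}
(\cite{kas}, \S3.3.) {\em There are isomorphisms of $G$-graded spaces}
$$\Tor^{\fB(V)}_{i,j}\cong\IH^{j-i}(Y_j;\CL_j(V)).$$

The sign convention can be read off from the case $i=j=2$, where both sides equal $\operatorname{Ker}(1+c)$.

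\subsection{}\label{two}
We use two modules over $S_n$. Each has one basis vector $x_{ab}$ of degree $(ab)$ for every transposition.

(a) $V_n^+$: \ $x_{ab}=-x_{ba}$ and $\sigma x_{ab}=x_{\sigma a,\sigma b}$.

(b) $V_n^-$: \ $x_{ab}=x_{ba}$ and $\sigma x_{ab}=\sgn(\sigma)x_{\sigma a,\sigma b}$.

By definition $\fB_n=\fB(V_n^+)$. The relations of $\CE_n$ lie in $\operatorname{Ker}(1+c)$. In both modules $(ab)$ acts on $x_{ab}$ by $-1$.

Let $\CL_{j,n}$ be the permutation local system on $Y_j^o$ whose basis consists of the $j$-tuples of transpositions in $S_n$. The generators of the braid group act by the Hurwitz moves $(s,s')\mapsto(ss's,s)$. We grade $\CL_{j,n}$ by the product of the tuple.

\subsection{Lemma}\label{perm}
(Cf.\ Vendramin \cite{v}.) {\em The graded local systems $\CL_j(V_n^+)$ and $\CL_j(V_n^-)$ are both isomorphic to $\CL_{j,n}$.}

{\em Proof.} For $V_n^-$ this is immediate. For $V_n^+$, map $x_{ab}$ to the unit vector $\gamma_{ab}=(e_a-e_b)/\sqrt2$ in the Clifford algebra of $\mathbb R^n$. For every vector $v$ we have $\gamma_{ab}v=-((ab)v)\gamma_{ab}$. Hence the product map from $(V_n^+)^{\otimes j}$ to the Clifford algebra is invariant under $-c$.

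A monomial of degree $g\in S_n$ goes to one of the two lifts $\pm\tilde g$ of $g$ to the Pin group. Fix $\tilde g$ for each $g$, and choose the sign of each monomial so that it goes to $\tilde g$. The braid group permutes the resulting basis. $\Box$

\subsection{}\label{hurwitz}
By the Riemann existence theorem, $\CL_{j,n}$ is the direct image of the constant sheaf from the {\em Hurwitz covering} of $Y_j^o$. A point of this covering is a covering of $\BA^1$ of degree $n$, simply branched over $j$ given points, with the sheets numbered over large positive $t$. The product of the tuple is the monodromy around $\infty$.

Any union of components of the Hurwitz covering, and any covering of $Y_j^o$ dominated by such a union, gives a direct summand of $\CL_{j,n}$. In particular $\CL_{j,n}$ is a direct summand of $\CL_{j,n'}$ for $n'\geq n$.

\section{Two sources of intersection cohomology}

This section contains two nonvanishing criteria. We use the decomposition theorem and the relative hard Lefschetz theorem \cite{bbd}, in the manner of \cite{cm}.

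\subsection{}
Let $\rho:U\lra Y$ be a morphism of irreducible varieties of the same dimension, not necessarily proper. We call $\rho$ {\em small} if it is generically finite and, for every irreducible closed subset $T\neq U$, the general fibre of $\rho|_T$ has dimension $<\codim T$.

If $\rho$ is proper and small and $U$ is smooth, then $\IH^\bullet(Y;L_\rho)=H^\bullet(U)$. The next theorem recovers one class of this kind without asking for a small compactification.

\subsection{Theorem}\label{disc thm}
{\em Let $B$ be a smooth irreducible quasiprojective variety of dimension $m$, let $Y$ be an irreducible affine variety of dimension $N$, and put $U=B\times\BA^{N-m}$. Let $\rho:U\lra Y$ be a morphism such that

{\em (a)} the induced map $U\lra B\times Y$ is finite;

{\em (b)} $\rho(B\times0)$ is a point;

{\em (c)} $\rho$ is small.

Then $\IH^{2m}(Y;L_\rho)\neq0$.}

{\em Proof.} Choose a projective compactification $\bar B$ of $B$. Normalize the closure of the image of $U$ in $\bar B\times Y$ in the function field of $U$, and resolve the singularities outside $U$. We get a smooth variety $X$, projective over $\bar B\times Y$. By (a), the preimage of $B$ in $X$ is $U$.

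We keep the name $\rho$ for the projective map $X\lra Y$. Let $\eta\in H^2(X)$ be the class of a $\rho$-ample line bundle. Fix a decomposition
$$K:=R\rho_*\BC[N]=\oplus_i\ P^i[-i],$$
where the $P^i$ are semisimple perverse sheaves. The sheaf $\IC(L_\rho)$ is a summand of $P^0$, and all the remaining summands of $K$ have support different from $Y$. Fix a stratification of $Y$ by smooth connected strata, adapted to all the $P^i$.

Now take a general point $\beta\in B$ and put $\Delta=\beta\times\BA^{N-m}$. This is a closed subvariety of $X$, and $Z=\rho(\Delta)$ is closed by (a). Let
$$d\in H^{2m}(X)=H^{2m-N}(Y;K)$$
be the class of $\Delta$. It comes from the group $H_Z^{2m-N}(Y;K)$ of cohomology with supports in $Z$. We make three observations.

(i) {\em $d\neq0$.} By (b), the closure of $B\times0$ in $X$ is complete. It meets $\Delta$ transversally in one point.

(ii) {\em $\eta\cup d=0$.} This class is the Gysin image of $\eta|_\Delta$, and $H^2(\Delta)=0$.

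(iii) {\em Let $P$ be a summand of $P^i$, $i\geq0$, with support different from $Y$. Then the component of $d$ in $P[-i]$ is zero.}

To prove (iii), let $S$ be a non-open stratum and $s=\dim S$. Let $T$ be the closure in $U$ of an irreducible component of $\rho^{-1}(S)\cap U$. Put $k=\codim T$, and let $e$ be the dimension of the general fibre of $\rho|_T$. Then $N-k-e\leq s$, and $e<k$ by (c). Since $\beta$ is general, $T\cap\Delta$ is empty or has dimension $N-k-m$. We have
$$2(N-k-m)=(N-k-e)+(N-2m)-(k-e)<s+N-2m.$$
Hence, whenever $Z\cap S$ is nonempty,
$$s-2\dim(Z\cap S)>2m-N.$$
The complex $i_S^!P$ has locally constant cohomology sheaves, in degrees $\geq-s$. So $H^l_{Z\cap S}(S;i_S^!P)=0$ for $l<s-2\dim(Z\cap S)$, and in particular for $l\leq2m-N$. As $P$ vanishes on the open stratum, we get $H^l_Z(Y;P)=0$ for $l\leq2m-N$. The component in question comes from $H_Z^{2m-N-i}(Y;P)$, so (iii) follows.

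Suppose now that the component of $d$ in $\IC(L_\rho)$ is zero. By (i) and (iii), the largest $i$ for which $d$ has a nonzero component $d_i$ in $P^i[-i]$ is negative. For $i<0$ the map $\eta:P^i\lra P^{i+2}$ is a split injection, by the relative hard Lefschetz theorem. The component of $\eta\cup d$ in $P^{i+2}[-i-2]$ is the image of $d_i$ under this map, so it is nonzero. This contradicts (ii). $\Box$

\subsection{Lemma}\label{forms}
{\em Let $\rho:X\lra Y$ be a dominant generically finite map of smooth irreducible varieties. Let a finite group $W$ act on $X$ over $Y$, and let $\epsilon$ be a character of $W$. Suppose that $X$ carries a nonzero $p$-form which transforms by $\epsilon$ and is holomorphic on a smooth compactification. Then $\IH^p(Y;L_\rho^\epsilon)\neq0$, where $L_\rho^\epsilon$ is the $\epsilon$-isotypic part of $L_\rho$.}

{\em Proof.} Holomorphic forms are birational invariants. So we may take a smooth projective model $\bar X$ of $X$ that maps to a compactification of $Y$. Let $Y^o\subset Y$ be a small dense open subset and $X^o$ its preimage.

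By the decomposition theorem, the restriction
$$H^p(\bar X)\lra H^p(X^o)=H^p(Y^o;L_\rho)$$
factors through $\IH^p(Y;L_\rho)$. It is injective on holomorphic forms (\cite{d}, 3.2.13), and the class of our form lies in $H^p(Y^o;L^\epsilon_\rho)$. $\Box$

\section{Coverings of genus two and a relation of degree 14}

In this section we apply Theorem \ref{disc thm} with $N=14$ and $m=6$. We describe a covering of genus $2$ and degree $6$ by the equation that relates it to the hyperelliptic map.

\subsection{}\label{family}
Let $B$ be the variety of the following data: distinct numbers $a_1,\ldots,a_6$ with $(a_1,a_2,a_3)=(0,1,-1)$, and a monic cubic $u(x)$ whose roots $r_1,r_2,r_3$ are distinct and differ from the $a_i$. It is smooth and irreducible of dimension $6$. Put $P=\prod_i(x-a_i)$.

A point of $U$ is a point of $B$ together with polynomials $w(x)$, $Q(x)$ of degree $\leq6$ such that $u^2$ divides $w^2-PQ$. We write
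$$w^2-PQ=u^2f,\qquad \Phi(x,t)=Pt^2-2wt+Q,$$
and regard $P,w,Q,f$ as binary sextics in $x$.

Since $P$ is invertible modulo $u^2$, we have $Q=Q_0+\varphi u^2$. Here $Q_0$ is the remainder of $w^2P^{-1}$ modulo $u^2$, and $\varphi\in\BC$ is arbitrary. Thus $U=B\times\BA^8$, with coordinates $(w,\varphi)$ on the second factor. We give the weights $1,2,2,1$ to $w,\varphi,Q,t$ respectively.

If $f=0$, then $P$ divides $w$ because $P$ is squarefree. So in this case $\Phi=P\,(t-t_0)^2$ for some $t_0$.

Translations of $t$ act freely on each fibre $\BA^8$ and preserve $f$, and the subspace $\{\deg w\leq5\}\cong\BA^7$ is a slice. On the slice, $f$ is a weighted homogeneous map to the $7$-dimensional space of sextics, and it vanishes only at the origin. Hence it is finite there. The sextics divisible by the square of a form of degree $\delta$ have codimension $\delta$. We obtain:

(a) {\em the locus $f=0$ has codimension $7$ in $U$. The locus where $f$ is divisible by the square of a form of degree $\delta$ has codimension $\geq\delta$, for $\delta=1,2,3$.}

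\subsection{The branch map}\label{branch}
Let $\Gamma\subset\BP^1\times\BP^1$ be the curve $\Phi=0$. It meets the line $t=\infty$ transversally at the six points $x=a_i$. We distinguish three types of points of $U$.

(I) $f=0$.

(II) $f\neq0$, and $\Phi$ is divisible by some $t-t_0$.

(III) $f\neq0$, and $\Phi$ has no such factor.

In type II we have $w^2-PQ=(w-t_0P)^2$, so $f$ is a square. By \ref{family}(a), type III is dense.

In type III the projection $t:\Gamma\lra\BP^1$ is finite flat of degree $6$. Where $P\neq0$, the equation of $\Gamma$ reads $(Pt-w)^2=u^2f$. Let $C\lra\Gamma$ be the partial normalization obtained by adjoining $y=(Pt-w)/u$ near the fibres $x=r_k$. Thus $C$ is the curve $y^2=f$ where $P\neq0$, and $C=\Gamma$ where $u\neq0$.

The quotient $\CO_C/\CO_\Gamma$ has length one at each of the three points $(r_k,t_k)$, where $t_k=w(r_k)/P(r_k)$, and it vanishes elsewhere. Therefore
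$$\Disc_x\Phi=\Disc(P)\cdot\rho(t)\cdot\prod_{k=1}^3(t-t_k)^2,\leqno{\rm(a)}$$
where $\rho(t)$ is the discriminant of $C$ over the $t$-line. It is monic of degree $14$. By density the division in (a) is exact at every point of $U$, and we get a weighted homogeneous morphism
$$\rho:U\lra Y_{14}.$$
In type I we have $\rho=(t-t_0)^{14}$. The other two types look as follows.

(b) {\em Type II.} Here $w-t_0P=uv$ for a nonzero binary cubic $v$, and
$$\Phi=(t-t_0)G,\qquad G=P\,(t-t_0)-2uv.$$
All the $t_k$ equal $t_0$, so $\rho$ is proportional to $(t-t_0)^4\Disc_xG$. The curve $G=0$ consists of the graph of the function $t_0+2uv/P$ and of the vertical lines $x=a_i$ with $v(a_i)=0$. There are at most three such lines, so the function has degree $\geq3$; its poles are simple. Its critical values are roots of $\rho$, and so are the values of $t$ at which its graph meets a vertical line.

(c) {\em Type III.} Here $\Gamma$ is the union of a reduced curve $\Gamma_0$, finite of degree $2$ over the $x$-line, and of some vertical lines $x=a_i$. The line $x=a_i$ occurs if and only if $w(a_i)=Q(a_i)=0$. Since $P$ is squarefree, this happens if and only if $a_i$ is a multiple root of $f$. So there are at most three such lines.

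Let $\delta$ be the largest degree of a form whose square divides $f$. The normalization $\tilde\Gamma_0$ is a curve of genus $2-\delta$ if $\delta\leq2$, and a pair of lines if $\delta=3$. The function $t$ is nonconstant on each component of $\tilde\Gamma_0$, has total degree between $3$ and $6$, and is branched only over roots of $\rho$.

Finally, let $x_0$ be a multiple root of $f$. Then {\em at every point of $\tilde\Gamma_0$ over $x_0$, the value of $t$ is a root of $\rho$.} Indeed, if $P(x_0)\neq0$, such a point maps to a singular point of $y^2=f$. If $P(x_0)=0$, it maps to a point where $\Gamma_0$ meets the vertical line. In both cases it maps to a singular point of $C$ with $t\neq\infty$.

\subsection{Lemma}\label{finite}
{\em One has $\rho^{-1}(t^{14})=B\times0$, and the map $U\lra B\times Y_{14}$ is finite.}

{\em Proof.} A connected covering of $\BP^1$ branched over at most one point has degree one. Suppose that $\rho=t^{14}$. Type II is then excluded by \ref{branch}(b). Type III is excluded by \ref{branch}(c), since $\tilde\Gamma_0$ has at most two components and degree at least $3$. Hence $\Phi=Pt^2$. Finiteness follows from the graded Nakayama lemma, all the weights being positive. $\Box$

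\subsection{Lemma}\label{small}
{\em The map $\rho$ is small.}

{\em Proof.} Fix a point of $Y_{14}$, and let $R\subset\BC$ be its set of roots. We bound the dimension of each type in the fibre over this point.

Two remarks will be used. First, there are only finitely many coverings of $\BP^1$ of degree $\leq6$ branched inside $R$. Second, if $f\neq0$, the curve $\Gamma$, taken up to the action of $\PGL_2$ on $x$, determines the point of $U$ up to finitely many choices. Indeed, a numbering of the points at $t=\infty$ fixes the coordinate $x$, and $u$ divides $w^2-PQ$.

{\em Type I} has dimension $\leq6$ in the fibre, since $t_0$ is determined.

{\em Type II} is finite in the fibre. By \ref{branch}(b) we have $t_0\in R$, and there are finitely many choices for the graph up to $\PGL_2$. Each vertical line passes through one of the finitely many points of the graph with $t\in R$.

{\em Type III, with a given $\delta$,} has dimension $\leq\max(\delta-1,0)$ in the fibre. To see this, note that there are finitely many choices for the pair $(\tilde\Gamma_0,t)$. Once $x:\tilde\Gamma_0\lra\BP^1$ is chosen, there are finitely many choices for the vertical lines, as in type II. It remains to count the maps $x$ up to $\PGL_2$. For $\delta>0$, by \ref{branch}(c), some fibre of $x$ is one of the finitely many divisors of degree $2$ supported on $t^{-1}(R)$. Call this divisor $D$.

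If $\delta=0$, then $x$ is the hyperelliptic map, which is unique.

If $\delta=1$, then $x$ is given by the complete linear system $|D|$ on a curve of genus one.

If $\delta=2$, then $x$ is given by a pencil in $|\CO_{\BP^1}(2)|$ containing $D$. This leaves one parameter.

If $\delta=3$, then $x$ amounts to an isomorphism between two lines with one prescribed value. This leaves two parameters.

Now let $T\subset U$ be irreducible and closed, and let $e$ be the dimension of the general fibre of $\rho|_T$. If $e>0$, the general point of $T$ is either of type I, or of type III with $\delta\geq2$. By \ref{family}(a), we have $e\leq6<7\leq\codim T$ in the first case and $e\leq\delta-1<\codim T$ in the second. So either $e=0$ or $e<\codim T$. Taking $T=U$ shows that $\rho$ is generically finite, and the lemma follows. $\Box$

\subsection{Lemma}\label{summand}
{\em The local system $L_\rho$ is a direct summand of the part of $\CL_{14,6}$ of degree $1\in S_6$.}

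{\em Proof.} By Lemma \ref{small}, $\rho$ is dominant. So a general point of $U$ is of type III, with $f$ and $\rho$ squarefree. Then $C$ is a smooth curve of genus $2$, and $t$ is a simply branched covering of degree $6$. It is unramified over $\infty$, where its sheets are numbered by $a_1,\ldots,a_6$.

These data determine the point of $U$. Indeed, $x$ is the hyperelliptic map, normalized by its values at the first three poles of $t$. The polynomial $\Phi$ is the equation relating $x$ and $t$, and $u^2$ is the largest square dividing $w^2-PQ$. Thus $U$ is birational over $Y_{14}$ to a component of the Hurwitz covering with trivial monodromy at $\infty$. $\Box$

\subsection{Theorem}\label{rel thm}
{\em Let $n\geq6$ and $V=V_n^\pm$. The space $\Tor_{2,14}^{\fB(V)}$ has a nonzero component of degree $1\in S_n$. In particular $\fB(V)$ is not quadratic, and $\CE_n\neq\fB_n$.}

{\em Proof.} By Lemmas \ref{finite} and \ref{small}, Theorem \ref{disc thm} applies and gives
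$$\IH^{12}(Y_{14};L_\rho)\neq0.$$
By Lemma \ref{summand}, \ref{hurwitz} and Lemma \ref{perm}, $L_\rho$ is a direct summand of the part of $\CL_{14}(V)$ of degree $1\in S_n$. Now apply Theorem \ref{dict} with $j=14$ and $i=2$. $\Box$

\subsection{Theorem}\label{fk thm}
{\em For $n\geq6$ the algebra $\CE_n$ contains a polynomial algebra on an element of degree $14$. In particular $\dim\CE_n=\infty$.}

{\em Proof.} Let $V=V_n^+$ and $\fB_n=T(V)/I$. Let $I'$ be the ideal generated by the $I_j$ with $j\leq13$. It is a graded Hopf ideal. So $\fB'=T(V)/I'$ is a braided Hopf algebra, and it is a quotient of $\CE_n$.

The map $\fB'\lra\fB_n$ is bijective in degrees $\leq13$, and its kernel in degree $14$ is $\Tor_{2,14}^{\fB_n}$. By Theorem \ref{rel thm}, this kernel contains an element $z\neq0$ of degree $1\in S_n$.

The element $\Delta z-z\otimes1-1\otimes z$ involves only degrees $\leq13$ and maps to zero in $\fB_n\otimes\fB_n$. Hence $z$ is primitive. Its $S_n$-degree is trivial, so $c(z\otimes z)=z\otimes z$. Therefore the component of $\Delta(z^k)$ of bidegree $(14,14k-14)$ is $k\,z\otimes z^{k-1}$. By induction, $z^k\neq0$ for all $k$. The same is then true for any homogeneous lift of $z$ to $\CE_n$. $\Box$

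\subsection{Remark}
The following count, which the proof does not use, suggested the construction. The subrings $\BC+tF+t^2\BC[t]^n$ of $\BC[t]^n$, where $F\subset\BC^n$ is a subspace of codimension $2$ containing $1$, form a Grassmannian of dimension $2(n-3)$. Families of this kind appear in Brakenhoff's lower bounds for the number of subrings of $\BZ^n$, cf.\ \cite{br}.

These subrings are coverings of arithmetic genus $2$ with discriminant $t^{2n+2}$. So one expects the Grassmannian to contribute to $\Tor_i$ with
$$i=(2n+2)-4(n-3)=14-2n.$$
This equals $2$ exactly when $n=6$.

\section{A vanishing theorem and the Nichols algebra}

In this section $V=V_n^\pm$ and $\fB=\fB(V)$. As in \cite{khs}, we mark a point of the line and attach a highest weight module to it. We show that a particular Verma module is irreducible if $\dim\fB<\infty$, and then contradict the resulting vanishing of cohomology.

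\subsection{}
Let $H=\fB\#\BC S_n$ be the bosonization. It is an ordinary Hopf algebra, with $\Delta x=x\otimes1+g\otimes x$ for $x\in V_g$. Let $\phi$ be the automorphism of $H$ that acts by $(-1)^j$ in degree $j$. For $x\in V_g$ we have $S^2x=g^{-1}xg=-x$. So $S^2=\phi$, and $\phi S=S^{-1}$.

The formula $h\triangleright a=h_{(1)}\,a\,\phi S(h_{(2)})$ defines a left action of $H$ on itself. For $b\in\fB$ put $\sigma(b)=b\triangleright1$. This map plays the role of the Shapovalov form.

\subsection{Lemma}\label{steinberg}
{\em If $\dim\fB<\infty$, then $\sigma$ is injective.}

{\em Proof.} We use the standard theory of integrals, and the computation is that of Radford's trace formula, cf.\ \cite{r}, Chapter 10.

The algebra $\fB$ is Frobenius, and its socle is its one-dimensional top component $\BC\Lambda_0$. The kernel of $\sigma$ is a left ideal. So it is enough to show that $\sigma(\Lambda_0)\neq0$.

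The element $\Lambda=\Lambda_0\sum_{g\in S_n}g$ is a right integral of $H$. Hence
$$\Lambda_{(1)}a\otimes\Lambda_{(2)}=\Lambda_{(1)}\otimes\Lambda_{(2)}S(a)\qquad(a\in H).$$
Choose $\lambda\in H^*$ with $\lambda(h_{(1)})h_{(2)}=\lambda(h)1$ for all $h$ and $\lambda(\Lambda)=1$. Then
$$a=\lambda(\Lambda_{(1)}a)\,S^{-1}(\Lambda_{(2)})\qquad(a\in H).$$
Taking the trace of the identity map, we get
$$\dim H=\lambda\bigl(\Lambda_{(1)}S^{-1}(\Lambda_{(2)})\bigr)=\lambda(\Lambda\triangleright1)=n!\,\lambda(\sigma(\Lambda_0)).\quad\Box$$

\subsection{Theorem}\label{vanish}
{\em Let $\CK$ be the rank one local system defined by the square root of the function $t_1\cdots t_j$ on $Y_j$, where $t_1,\ldots,t_j$ are the roots. If $\dim\fB<\infty$, then}
$$\IH^\bullet(Y_j;\CL_{j,n}\otimes\CK)=0\qquad\text{\em for all }j\geq1.$$

{\em Proof.} Let $G=S_n\times\BZ$, and let the generator $\zeta$ of $\BZ$ act on $V$ by $-1$. Adjoin a vector $y$ of degree $\zeta$ on which $G$ acts trivially. Put $A=\fB(V\oplus\BC y)$. Let $A^1=\fB y\fB$ be its part of degree one in $y$.

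We claim that the surjection $\fB\otimes\fB\lra A^1$, $a\otimes b\mapsto ayb$, is bijective.

In the bosonization $A\#\BC G$, the component of $\Delta(ayb)$ with second factor $y$ is $a\zeta b\otimes y=a\phi(b)\zeta\otimes y$. So there is a well defined linear map $\partial:A^1\lra\fB$ with $\partial(ayb)=a\phi(b)$. For $b\in\fB$, consider the element $\ad(b)y=b_{(1)}yS(b_{(2)})$ of $A^1$. It satisfies
$$\partial(\ad(b)y)=\sigma(b).$$
By Lemma \ref{steinberg}, the space $\ad(\fB)y$ has dimension $\dim\fB$.

This space consists of right coinvariants for the Hopf projection $A\#\BC G\lra\fB\#\BC G$ that kills $y$. By the fundamental theorem on Hopf modules, the multiplication $\ad(\fB)y\otimes\fB\lra A^1$ is injective. So $\dim A^1\geq(\dim\fB)^2$, which proves the claim.

Thus $A$ agrees with the free product $\fB*\BC[y]$ in degrees $\leq1$ in $y$. Their bar complexes agree in the same range. In positive homological degrees, the $\Tor$ of a free product is the direct sum of the $\Tor$'s of the factors. Hence, for $j\geq1$, the space $\Tor^A_{i,j+1}$ has no component of degree one in $y$.

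The part of $\CL_{j+1}(V\oplus\BC y)$ of degree one in $y$ is a direct image under the finite map $Y_j\times\BA^1\lra Y_{j+1}$. The coordinate $s$ on $\BA^1$ marks the position of $y$. The double braiding of $V$ with $y$ is $-1$. So the local system upstairs is $\CL_j(V)$ twisted by the square root of $\prod_i(t_i-s)$. Finite direct images commute with minimal extensions, and translations reduce us to $s=0$. The assertion now follows from Theorem \ref{dict} and Lemma \ref{perm}. $\Box$

\subsection{Coverings with four double poles}\label{legendre}
Put $q(z)=z(z-1)(z-\mu)$, where $\mu\neq0,1$. Let $M$ be the $10$-dimensional variety of rational functions
$$F(z)=\kappa\,\frac{N(z)}{q(z)^2},$$
where $\kappa\neq0$ and $N$ is monic of degree $8$ and prime to $q$.

Such a function has degree $8$, with double poles at $0,1,\mu,\infty$. Its remaining critical points are the roots of $D=N'q-2Nq'$, a polynomial of degree $10$ with leading coefficient $2$. The critical values $t_1,\ldots,t_{10}$ define a map $\pi:M\lra Y_{10}$. Its fibres are finite, by the Riemann existence theorem, so it is dominant.

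Number the sheets near $t=\infty$ so that the sheets $2k-1$ and $2k$ meet at the $k$-th pole. This shows that $M$ is generically dominated by a union of components of the Hurwitz covering. By \ref{hurwitz},

(a) {\em $L_\pi$ is a direct summand of $\CL_{10,8}$.}

Let $z_1,\ldots,z_8$ be the roots of $N$. We have $D(z_i)=N'(z_i)q(z_i)$, and $D(p)=-2N(p)q'(p)$ at each root $p$ of $q$. By the symmetry of resultants, up to nonzero constant factors,
$$\prod_{D(x)=0}N(x)=\Disc(N)\prod_iq(z_i),\qquad
\prod_{D(x)=0}q(x)=\Disc(q)\prod_iq(z_i).$$
Consequently
$$t_1\cdots t_{10}=\mathrm{const}\cdot\frac{\kappa^{10}\Disc(N)}{\Disc(q)^2\,\prod_iq(z_i)}.\leqno{\rm(b)}$$

\subsection{Theorem}\label{nich thm}
{\em The Nichols algebras $\fB(V_n^+)$ and $\fB(V_n^-)$ are infinite dimensional for all $n\geq8$.}

{\em Proof.} Let $X_0$ be the $9$-dimensional variety of tuples $(\mu,z_i,y_i)$, $1\leq i\leq8$, with $y_i^2=q(z_i)\neq0$. It is an open part of the eighth fibre power of the Legendre family. Put $X=X_0\times\BC^*$, with coordinate $\kappa$ on the second factor.

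The group $W=(\BZ/2)^8\rtimes S_8$ acts on $X$ by changing the signs of the $y_i$ and permuting the indices. The quotient is $M$. Let $\epsilon$ be the character of $W$ that equals $-1$ on each sign change and on each transposition. By \ref{legendre}(b), a square root of $t_1\cdots t_{10}$ on $X$ is a constant multiple of
$$\frac{\kappa^5\prod_{i<k}(z_i-z_k)}{\Disc(q)\,y_1\cdots y_8}.$$
This function transforms by $\epsilon$. Hence the $\epsilon$-isotypic part of the direct image of $\BC$ under $X\lra Y_{10}$ is $L_\pi\otimes\CK$.

The classical form
$$\omega=d\mu\wedge\frac{dz_1}{y_1}\wedge\cdots\wedge\frac{dz_8}{y_8}$$
on $X_0$ also transforms by $\epsilon$. We check that it is square integrable. Let $\alpha(\mu)$ be the area of the curve $y^2=q(z)$ with respect to the form $dz/y$. It grows logarithmically at $\mu=0$ and $\mu=1$, and it is $O(|\mu|^{-1}\log|\mu|)$ at $\infty$. So the integral of $\alpha(\mu)^8$ over the $\mu$-plane converges.

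A square integrable holomorphic form of top degree extends holomorphically to every smooth compactification. Thus $\omega$ is holomorphic on $\bar X_0\times\BP^1$, where $\bar X_0$ is a smooth compactification of $X_0$. Lemma \ref{forms} gives
$$\IH^9(Y_{10};L_\pi\otimes\CK)\neq0.$$
By \ref{legendre}(a) and \ref{hurwitz}, it follows that $\IH^9(Y_{10};\CL_{10,n}\otimes\CK)\neq0$ for all $n\geq8$. By Theorem \ref{vanish}, $\fB$ cannot be finite dimensional. $\Box$

\subsection{Corollary}\label{pointed}
{\em Let $n\geq8$. Every finite dimensional pointed complex Hopf algebra whose group of grouplike elements is $S_n$ is isomorphic to $\BC S_n$.}

{\em Proof.} Suppose not, and pass to the graded Hopf algebra associated with the coradical filtration. It contains the Nichols algebra of some simple Yetter--Drinfeld module over $S_n$, and this Nichols algebra is then finite dimensional.

By \cite{afgv}, Theorem 1.1, for $n\geq7$ the only simple modules whose Nichols algebra can be finite dimensional are the two modules $V_n^\pm$ of \ref{two}. Theorem \ref{nich thm} excludes both. $\Box$

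\end{document}
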